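\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\x}{\times}
\newcommand{\del}{\partial}
\newcommand{\Si}{\Sigma}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newtheorem{quest}{Question}

\title{On the Fintushel--Stern fiber sums with the same Seiberg--Witten invariants}
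\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer a question of Fintushel and Stern by showing that, for $n\geq 2$ and
arbitrary fibered knots $K_1$, $K_2$ of genus $g$, a fiber sum of the knot surgery
manifolds $E(n)_{K_1}$ and $E(n)_{K_2}$ is determined up to diffeomorphism by $n$,
$g$ and the parity of its intersection form.
\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{s:intro}

Let $K\subset S^3$ be a fibered knot of genus $g\geq 1$ and $E(n)_K$ the result of
knot surgery, using $K$, along a regular fiber of the elliptic surface $E(n)$.
Fintushel and Stern~\cite{FS98} proved that $E(n)_K$ is homeomorphic to $E(n)$ and
that, for $n\geq 2$, its Seiberg--Witten invariant determines the Alexander
polynomial of $K$. In~\cite{FS04} they showed that $E(n)_K$ carries a Lefschetz
fibration with fiber $\Si$ of genus $2g+n-1$, which is a twisted fiber sum of two
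copies of a fibration on a blown-up ruled surface $M(n,g)$. Given two fibered knots
of genus $g$, they formed the simply connected symplectic $4$-manifold
\[
Y(n;K_1,K_2)=E(n)_{K_1}\,\#_\Si\, E(n)_{K_2}
\]
and found that its Seiberg--Witten invariant does not detect the knots. This
gave infinite families of candidates for simply connected $4$-manifolds which are
homeomorphic and have the same Seiberg--Witten invariants, but are not
diffeomorphic. Fintushel and Stern asked whether these manifolds are diffeomorphic
(see also the introduction of~\cite{PY11}).

Yun~\cite{Yu08} found diffeomorphisms between some of them, keeping one of the two
knots fixed, and Park and Yun~\cite{PY11} treated infinite families of Kanenobu
knots when $n=2$. Both papers use Hurwitz equivalences between explicit monodromy
factorizations. To our knowledge, no result was available for arbitrary knots. A
problem of the same kind, concerning genus two fibrations, was solved very recently:
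Akhmedov and Katzarkov~\cite{AK26} proved that the two deformation types of
Horikawa surfaces with $c_1^2$ divisible by $16$ are diffeomorphic, and together
with Auroux~\cite{AAK26} that those with $c_1^2=16$ are symplectomorphic.

Here we answer the question of Fintushel and Stern for every $n\geq 2$, for all
fibered knots and for all identifications of the fibers.

We describe the manifolds first. Let $S$ be a closed, oriented surface of genus $g$
and $D\subset S$ a disk with points $p_1,\ldots,p_{2n}$ in its interior, and put
$S^\circ=S\setminus\mathrm{int}\,D$. Let $\pi\colon\Si\to S$ be the double cover
branched at the $p_i$'s and trivial over $S^\circ$. We call $\iota$ its deck
involution and $S^L$, $S^R$ the two components of $\pi^{-1}(S^\circ)$. The annulus
$A=S^1\x[-1,1]$ has the involution $j(\theta,s)=(-\theta,-s)$. Choose complex
structures making $\iota$ and $j$ holomorphic, blow up $\Si\x A$ at the $4n$ fixed
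points of $\iota\x j$, and let $W$ be the quotient by the induced involution. Then
$W$ fibers over the disk $A/j$ with two singular fibers, and $\del W=\Si\x S^1$.

Given $\psi_1,\ldots,\psi_k$ in the mapping class group $\Mod(\Si)$, choose
disjoint disks $\Delta_1,\ldots,\Delta_k\subset S^2$ and let
\[
X(\psi_1,\ldots,\psi_k)
\]
be obtained from $\Si\x S^2$ by replacing each $\Si\x\Delta_i$ with a copy of $W$,
glued by $\psi_i\x\id$. Then $M(n,g)=X(1)$. View the monodromy of $K$ as a
diffeomorphism $\varphi$ of $S^\circ$ equal to the identity near the boundary, and
let $\Phi\in\Mod(\Si)$ be given by $\varphi$ on $S^R$ and by the identity
elsewhere. By~\cite{FS04} (see also~\cite{Yu08}),
\[
E(n)_K=X(1,\Phi).
\]
Indeed, the part of $X(1,\Phi)$ lying over $D$ is the complement of a regular fiber
in $E(n)$, and the part lying over $S^\circ$ is the product of a circle with the
exterior of $K$. Hence, if the fibers are identified by $\psi\in\Mod(\Si)$, we have
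\[
E(n)_K\,\#_\Si\, M(n,g)=X(1,\Phi,\psi),\qquad
E(n)_{K_1}\,\#_\Si\, E(n)_{K_2}=X(1,\Phi_1,\psi,\psi\Phi_2),
\]
and $Y(n;K_1,K_2)$ corresponds to $\psi=1$.

\begin{thm}\label{t:main}
Fix $n\geq 2$ and $g\geq 1$. Let $K$, $K_1$, $K_2$ be fibered knots of genus $g$
and form the fiber sums with any $\psi\in\Mod(\Si)$. Up to orientation-preserving
diffeomorphism,
\begin{enumerate}
\item[(1)] $E(n)_K\,\#_\Si\, M(n,g)$ depends only on $n$ and $g$;
\item[(2)] $E(n)_{K_1}\,\#_\Si\, E(n)_{K_2}$ depends only on $n$, $g$ and on
whether it is spin.
\end{enumerate}
In particular, for given $n$ and $g$, two of the manifolds $Y(n;K_1,K_2)$ are
diffeomorphic if and only if they are homeomorphic.
\end{thm}

\begin{rmk}\label{r:spin}
The fiber sums in Theorem~\ref{t:main}(2) are never spin when $n$ is odd. When $n$
is even both parities occur as $\psi$ varies. So there is exactly one
diffeomorphism type for odd $n$, and there are exactly two for even $n$.
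\end{rmk}

We use a handle slide from the work of Lisca and Parma~\cite{LP20} on embeddings of
rational balls in $\CP^2$. They place $2$-handles with relative framing $\pm1$ on
parallel tori, so that handle slides act by transvections on the coordinates of the
attaching curves, and then they decrease these coordinates. We place such handles on the
tori $c\x S^1\subset\Si\x S^1$, where $c$ is a curve in $\Si$. A handle of this
kind absorbs a Dehn twist in the gluing map, by a lemma of Gompf~\cite{Go10}. Two
such handles, lying in different copies of $W$, can be joined by a pair of pants to
produce a third one. This construction is the smooth form of the one used for
Horikawa surfaces in~\cite{AAK26}, where a single Dehn twist has to be absorbed.

The new step is Proposition~\ref{p:two}. We show that the pairs of pants, through
the Birman exact sequence, turn the equality $\pi_1(S^3)=1$ into the statement that
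the complement of a fiber in $E(n)_K$ absorbs \emph{every} mapping class. This uses
no information on the shape of $\varphi$, and it gives Theorem~\ref{t:main}(1). For
Theorem~\ref{t:main}(2) we show that the $S^1$-coordinate of the attaching curves
behaves like a winding number, and we reduce it modulo $2$ by further twists. Our
handling of winding numbers and point pushing is modeled on that of
Salter~\cite{Sa19}.

The argument needs at least four branch points, and so it leaves the following
case open.

\begin{quest}
Is Theorem~\ref{t:main} true for $n=1$?
\end{quest}

We make no claim about the symplectic structures, or about the other families
constructed in~\cite{FS04}. Section~\ref{s:prelim} sets up the calculus of handles
on parallel tori and recalls some facts on mapping class groups. We prove
Theorem~\ref{t:main} in Section~\ref{s:proof}.

\section{Horizontal handles and vanishing classes}\label{s:prelim}

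Let $N$ be a compact, oriented $4$-manifold and $T\subset\del N$ a torus with a
product neighborhood $T\x[0,3]$. A simple closed curve on a level $T\x\{s\}$
inherits a framing from that level. We say that a primitive class
$u\in H_1(T;\Z)$ \emph{vanishes in $N$} if a curve in the class $u$, lying on a
level, bounds a smooth, properly embedded disk in $N$ having self-intersection $-1$
with respect to this framing.

In that case a collar of $\del N$ and a tubular neighborhood of the disk form a
cobordism $C$ from $\del N$ to a $3$-manifold $M$. It consists of one $2$-handle
with framing $\pm1$ relative to the torus, which is called a \emph{horizontal}
handle~\cite{LP22}. Surgery on the attaching curve amounts to cutting along its
level and regluing by a Dehn twist. Thus $T\x[0,3]$ becomes a new product inside
$M$, in which a class $v$ on the levels above the attaching curve is parallel to
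the class
\begin{equation}\label{e:slide}
v+\ep\,(u\cdot v)\,u
\end{equation}
on the levels below it. Here $\ep=\pm1$ does not depend on $v$. This is the formula
behind the sliding map of~\cite[\S3]{LP20} and~\cite[Lemma~5.1]{TY12}.

Write $T=\mathbb R^2/\Z^2$. For $v\in\Z^2$ and an interval $J\subset[0,3]$, the
\emph{torus twist} $\tau^J_v$ of $\del N$ is given on $T\x J$ by
$(x,s)\mapsto(x+\rho(s)v,s)$, where $\rho$ increases from $0$ to $1$, and by the
identity elsewhere. Its isotopy class $\tau_v$ is independent of $J$, and
$\tau_{v+w}=\tau_v\tau_w$. Part~(2) of the next lemma is essentially
\cite[Lemma~2.2]{Go10}.

\begin{lemma}\label{l:horizontal}
Suppose that $u$ vanishes in $N$.
\begin{enumerate}
\item[(1)] Suppose that $v$ also vanishes, and that the disks for $u$ and $v$ are
disjoint and have their boundaries on different levels. Then $v+\ep(u\cdot v)u$
vanishes if the level of $v$ is the higher one, and $v-\ep(u\cdot v)u$ vanishes if
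it is the lower one.
\item[(2)] The twist $\tau_u$ extends to a diffeomorphism of $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Attach the handle along $u$ first. Inside $M$, move the attaching curve of the
second handle through the levels of the new product, to the other side of $u$. This
is a sequence of handle slides. It preserves the framing given by the levels, and
it changes the class according to~\eqref{e:slide} or its inverse. The core of the
resulting handle is the required disk.

(2) Put the attaching curve in $T\x\{3/2\}$ and choose $v$ with $u\cdot v=1$. The
map $F=\tau_v^{[0,1]}(\tau_v^{[2,3]})^{-1}$ is isotopic to the identity of
$\del N$, and it is the identity on $T\x[1,2]$. Using the isotopy on the collar and
the identity on the handle, we get a diffeomorphism of $C$ equal to the identity on
$\del N$ and to $F$ on $M$. By~\eqref{e:slide}, on $M$ the map $F$ is isotopic to
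$\tau_v^{[0,1]}(\tau^{[0,1]}_{v+\ep u})^{-1}$, that is, to
$(\tau_u^{[0,1]})^{-\ep}$. A second diffeomorphism of $C$ is given by
$(\tau_u^{[0,1]})^{\ep}\x\id$ on the collar and by the identity on the handle. The
composition of the two represents $\tau_u^{\ep}$ on $\del N$ and is isotopic to the
identity on $M$. Therefore it extends over $N$.
\end{proof}

From now on $\Si$ has genus $h\geq3$ and $\del N=\Si\x S^1$. Curves in $\Si$ are
simple and closed, and are taken up to isotopy. We write $t_c$ for the Dehn twist
along $c$. For an oriented curve $c$ we consider the torus $T_c=c\x S^1$, with the
basis
\[
\ga=[c\x\{\mathrm{pt}\}],\qquad \de=[\{\mathrm{pt}\}\x S^1].
\]
Co-orient $c$ so that $\tau_\ga=t_c\x\id$, and let $f_c\in H^1(\Si;\Z)$ count the
crossings with $c$ in that direction.

For $\psi\in\Mod(\Si)$ and $f\in H^1(\Si;\Z)=[\Si,S^1]$, let $(\psi,f)$ be the
isotopy class of the map $(x,\theta)\mapsto(\psi(x),\theta+f(x))$. These classes
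form a group. We have
\begin{equation}\label{e:twist}
\tau_{\ga+k\de}=(t_c,kf_c),\qquad \tau_\de=(1,f_c),
\end{equation}
and $(\psi,f)$ sends the class $\ga+k\de$ on $T_c$ to the class $\ga+(k+f(c))\de$
on $T_{\psi(c)}$. We introduce the following notation:
\begin{itemize}
\item $\Ext(N)$ is the group of those $(\psi,f)$ which extend to diffeomorphisms of
$N$;
\item $\cE(N)$ is the image of $\Ext(N)$ in $\Mod(\Si)$;
\item $\cV(N)$ is the set of curves $c$ such that $\ga+k\de$ vanishes in $N$ for
some $k\in\Z$.
\end{itemize}
Lemma~\ref{l:horizontal}(2) and~\eqref{e:twist} give two facts that we use
throughout:
\begin{equation}\label{e:VE}
t_c\in\cE(N)\ \text{ for every } c\in\cV(N),\qquad\text{and}\qquad
\cE(N)\ \text{preserves}\ \cV(N).
\end{equation}

Let $B$ be a disk with two holes, and parametrize its three boundary circles
counterclockwise. Given $N_1$ and $N_2$ with boundary $\Si\x S^1$, we let
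$N_1*N_2$ be the result of filling the two holes of $\Si\x B$ with $N_1$ and $N_2$.
Its boundary is again $\Si\x S^1$. The boundary curves of a pair of pants will be
called its \emph{cuffs}. Part~(2) below should be compared with the Lagrangian
construction in~\cite{AAK26}.

\begin{lemma}\label{l:pants}
Let $N=N_1*N_2$.
\begin{enumerate}
\item[(1)] If the class $\ga$ on $T_c$ vanishes in $N_1$ or in $N_2$, then it
vanishes in $N$.
\item[(2)] Let $P\subset\Si$ be a pair of pants with cuffs $c_0$, $c_1$, $c_2$,
oriented as the boundary of $P$. If $\ga+\de$ on $T_{c_i}$ vanishes in $N_i$ for
$i=1,2$, then $\ga-\de$ on $T_{c_0}$ vanishes in $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), extend the disk by the product of $c$ with an arc in $B$.

For (2), choose an orientation-\emph{reversing} diffeomorphism $F\colon B\to P$
taking the outer circle to $c_0$ and the $i$-th inner circle to $c_i$. The graph of
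$F$ is a surface in $\Si\x B$. Its boundary lies on the tori $T_{c_i}$, and
represents $\de-\ga$ for $i=0$ and $\de+\ga$ for $i=1,2$. The oriented normal bundle
of the graph is $F^*T\Si$, and under this identification the framings given by the
tori are the tangent fields of the cuffs. Hence the relative self-intersection of
the graph is $\deg(F)\chi(P)=+1$. Capping the two inner boundary circles with the
given disks yields an embedded disk of self-intersection $1-1-1=-1$.
\end{proof}

We close this section with some facts about $\Mod(\Si)$; see~\cite{FM12} for the
standard ones. If two curves $b$ and $c$ meet once, then $t_bt_c(b)=c$. The group
$\Mod(\Si)$ is generated by the twists along the \emph{Humphries curves}
$e_0,\ldots,e_{2h}$. Here $e_1,\ldots,e_{2h}$ is a chain, the curve $e_0$ meets
$e_4$ once and misses the others, and $e_0$, $e_1$, $e_3$ bound a pair of pants.

By a \emph{quadratic form} we mean a function $q\colon H_1(\Si;\Z/2)\to\Z/2$ with
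$q(x+y)=q(x)+q(y)+x\cdot y$. Its stabilizer in $\Mod(\Si)$ is denoted by
$\Mod[q]$. Results like the next one are well known (cf.~\cite{Ha21,Sa19}); we
include a proof that works for every $h\geq 3$.

\begin{lemma}\label{l:spin}
The group $\Mod[q]$ is generated by the twists along nonseparating curves with
$q=1$, and it acts transitively on nonseparating curves with $q=0$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset\Mod[q]$ be the subgroup generated by these twists, and let $x$
be a nonseparating curve with $q(x)=0$. We claim that $t_x^2\in\Gamma$. Choose
disjoint one-holed tori $\Theta_1,\Theta_2,\Theta_3$ with $x\subset\Theta_1$ and
with $q=1$ on all three nonzero classes of $\Theta_2$. This is possible because the
complement of $\Theta_1$ has genus at least two. Put $e=\del\Theta_2$. The
two-chain relation shows that $t_e\in\Gamma$.

Let $P$ be a pair of pants outside $\Theta_2\cup\Theta_3$ with cuffs $x$, $e$ and a
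third curve $x'$. Then $P\cup\Theta_2$ is a neighborhood of a chain of three curves
with classes $u$, $w$, $u+x$, where $u,w$ is a basis of $H_1(\Theta_2;\Z/2)$. All
three have $q=1$, so the three-chain relation gives $t_xt_{x'}\in\Gamma$. Next, pick
$y\subset\Theta_3$ with $q(y)=1$, and enlarge $P$ to a four-holed sphere having
$x$, $e$ and $y$ among its boundary curves. The lantern relation on this sphere
involves $x$, $x'$, $e$ and four curves of class $y$ or $x+y$, on which $q=1$. It
gives $t_x^{-1}t_{x'}\in\Gamma$, and the claim follows.

For $h\geq3$ the squares of the twists along nonseparating curves generate the
kernel of the action of $\Mod(\Si)$ on $H_1(\Si;\Z/2)$ \cite{Hu92}. Moreover, in
dimension at least six the orthogonal group of $q$ is generated by the
transvections along vectors with $q=1$ \cite{Di71}. Therefore $\Gamma=\Mod[q]$.

Finally, a nonseparating curve $x$ with $q(x)=0$ has a dual curve with $q=0$,
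because twisting along $x$ changes the value of $q$ on a dual curve. So $x$ is the
first member of a geometric symplectic basis on which the values of $q$ depend only
on the Arf invariant of $q$. A diffeomorphism matching two such bases preserves
$q$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

We return to the notation of Section~\ref{s:intro}. Since $n\geq2$, the genus
$h=2g+n-1$ of $\Si$ is at least three. Let $U(\psi_1,\ldots,\psi_k)$ be the
complement in $X(\psi_1,\ldots,\psi_k)$ of an open neighborhood of a regular fiber.
Thus $U(1)=W$ and $U(\psi_1,\ldots,\psi_k)=U(\psi_1,\ldots,\psi_{k-1})*U(\psi_k)$.

Let $\cA$ be the set of curves $\pi^{-1}(\alpha)$, where $\alpha\subset S$ is an
embedded arc meeting the branch set exactly in its two endpoints. Every such curve
meets another one exactly once, so it is nonseparating. Fix an embedded path in $D$
made of arcs $\alpha_i$ from $p_i$ to $p_{i+1}$, and set $a_i=\pi^{-1}(\alpha_i)$.
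The twists along $a_1$ and $a_2$ cover half twists, hence they preserve $\cA$. It
follows that $\cA$ contains every nonseparating curve in a regular neighborhood of
$a_1\cup a_2$. Let $\cZ\subset\Mod(\Si)$ be the group of lifts of those
diffeomorphisms of $S$ which are the identity near the branch points. It also
preserves $\cA$.

\begin{lemma}\label{l:W}
The class $\de$ vanishes in $W$ on every torus $T_c$. If $c\in\cA$, then $\ga$,
$\ga+\de$ and $\ga-\de$ vanish in $W$ as well.
\end{lemma}

\begin{proof}
Let $p$ be a fixed point of $\iota$ and let $c\in\cA$. Consider the annuli
\[
\{p\}\x A\qquad\text{and}\qquad c\x(\{0\}\x[-1,1])
\]
in $\Si\x A$. Each one is invariant under $\iota\x j$, which exchanges its boundary
circles and fixes two of its points. Each one has self-intersection zero with
respect to the torus framing of its boundary: use as a normal field a constant
vector in $T_p\Si$ for the first, and $\del/\del\theta$ for the second.

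After an equivariant isotopy near its two fixed points, we may assume that the
annulus is holomorphic there. Its proper transform then has self-intersection $-2$,
and it is the full preimage of a disk in $W$. This disk has self-intersection $-1$.
The circle $\{p\}\x S^1$ can be isotoped to any torus $T_c$, so we have proved the
statements on $\de$ and $\ga$.

Since $n\geq2$ we can choose $p\notin c$, and then the two disks are disjoint. As
$c$ is nonseparating, $p$ can be moved to either side of $c$ without crossing it.
Hence the two horizontal handles can be placed on parallel tori in either order.
Lemma~\ref{l:horizontal}(1) shows that both $\ga+\de$ and $\ga-\de$ vanish.
\end{proof}

\begin{lemma}\label{l:moves}
The oriented diffeomorphism type of $X(\psi_1,\ldots,\psi_k)$ does not change if we
\begin{enumerate}
\item[(1)] permute the $\psi_i$'s, or multiply all of them on the left by the same
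element;
\item[(2)] multiply one of them on the right by an element of $\cZ$;
\item[(3)] multiply $\psi_k$ on the left by an element of
$\cE(U(\psi_1,\ldots,\psi_{k-1}))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate from the definition. An element $\zeta\in\cZ$ has a
representative which commutes with $\iota$ and is holomorphic near its fixed
points. So $\zeta\x\id$ induces a diffeomorphism of $W$, and this gives (2).

For (3), let $(\chi,f)$ extend over $U(\psi_1,\ldots,\psi_{k-1})$. We may compose
the gluing map of the last copy of $W$ with $(\chi,f)$. The new gluing map differs
from $\chi\psi_k\x\id$ by a map of $\del W$ of the form $(1,f')$. The classes $f_c$
generate $H^1(\Si;\Z)$, so every such map extends over $W$ by
Lemmas~\ref{l:horizontal}(2) and~\ref{l:W}.
\end{proof}

We call $(\psi_1,\psi_2)$ a \emph{knot pair} if $\psi_2=\psi_1\Phi$, where $\Phi$
comes from a fibered knot as in Section~\ref{s:intro}. The only property of the
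monodromy $\varphi$ that we need is the presentation of $\pi_1(S^3)$ given by the
open book:
\begin{equation}\label{e:openbook}
\pi_1(S^\circ)\big/\big\langle\!\big\langle\, b^{-1}\varphi_*(b)\ :\
b\in\pi_1(S^\circ)\,\big\rangle\!\big\rangle=1,
\end{equation}
where the base point lies on $\del S^\circ$.

Let $D_1\subset D$ be a small disk around $\alpha_1$. Its preimage is an annular
neighborhood of $a_1$. Removing the interior of this annulus from $\Si$ leaves a
surface $\Si_1$ with two boundary circles $\del^+$ and $\del^-$. Cap them with disks
$D^+$ and $D^-$ and call the result $\Si'$. Then $\Si'$ is a double cover of $S$
branched at $p_3,\ldots,p_{2n}$, in which $D^\pm$ are the two lifts of $D_1$. Let
$\cA'$ be the set of curves in $\Si_1$ which cover arcs disjoint from $D_1$. Viewed
in $\Si$, they belong to $\cA$. Note that $\Phi$ acts on $\Si_1$ and on $\Si'$.

\begin{lemma}\label{l:pi1}
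The curves in $\cA'\cup\Phi(\cA')$ normally generate $\pi_1(\Si')$.
\end{lemma}

\begin{proof}
Let $G$ be the quotient of $\pi_1(\Si')$ by their normal closure. The preimage of
$D$ in $\Si'$ deformation retracts onto the chain $a_3\cup\cdots\cup a_{2n-1}$, so
its fundamental group maps trivially to $G$. Hence each $b\in\pi_1(S^\circ)$ defines
elements $b^L,b^R\in G$, carried by $S^L$ and $S^R$, and these elements generate
$G$.

The standard generators $b$ of $\pi_1(S^\circ)$ are represented by properly embedded
arcs. Join the ends of such an arc to $p_3$ and $p_4$ inside $D\setminus D_1$. The
corresponding curve of $\cA'$ imposes the relation $b^L=b^R$, and its image under
$\Phi$ imposes $b^L=\varphi_*(b)^R$. So $G$ is a quotient of the
group~\eqref{e:openbook}.
\end{proof}

Since $H_1(\Si)$ is generated by $a_2$ and the image of $H_1(\Si_1)$,
Lemma~\ref{l:pi1} also shows that
\begin{equation}\label{e:span}
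\psi_1(\cA)\cup\psi_2(\cA)\ \text{spans}\ H_1(\Si;\Z/2)\ \text{for every knot pair}\
(\psi_1,\psi_2).
\end{equation}

\begin{prop}\label{p:two}
If $(\psi_1,\psi_2)$ is a knot pair, then $\cE(U(\psi_1,\psi_2))=\Mod(\Si)$ and
$\cV(U(\psi_1,\psi_2))$ contains every nonseparating curve.
\end{prop}

\begin{proof}
We may assume that the pair is $(1,\Phi)$, and we write $\cE$ and $\cV$ for the
group and the set in the statement. By Lemmas~\ref{l:pants}(1) and~\ref{l:W} we
have $\cA\cup\Phi(\cA)\subset\cV$. In particular $t_{a_1}\in\cE$.

Let $F=\Si_1\cup D^+$ and let $x$ be the center of $D^+$. Pushing $D^+$ along a loop
$\ell\in\pi_1(F,x)$ gives a mapping class $\Push(\ell)$ of $\Si_1$, hence of $\Si$,
which is well defined up to powers of $t_{a_1}$. By the Birman exact
sequence~\cite[\S4.2]{FM12},
\[
\Pi=\{\ell\in\pi_1(F,x)\ :\ \Push(\ell)\in\cE\}
\]
is a subgroup. A pair of pants $P\subset\Si_1$ with cuffs $\del^+$, $c'$, $c''$
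determines, up to inversion, a simple loop $\ell_P$, namely the core of the annulus
$P\cup D^+$. Up to powers of $t_{a_1}$ we have
$\Push(\ell_P)=(t_{c'}t_{c''}^{-1})^{\pm1}$.

Suppose that $c'\in\cA\cup\Phi(\cA)$. The cuff $\del^+$ is isotopic to $a_1$, which
lies in both $\cA$ and $\Phi(\cA)$. So we can assign $c'$ to one of the pieces
$U(1)$, $U(\Phi)$ and $\del^+$ to the other, in such a way that
Lemmas~\ref{l:pants}(2) and~\ref{l:W} apply. They give $c''\in\cV$, and
by~\eqref{e:VE} we conclude that
\begin{equation}\label{e:lP}
\ell_P\in\Pi\quad\text{whenever}\quad c'\in\cA\cup\Phi(\cA).
\end{equation}

We claim that $\Pi=\pi_1(F,x)$. Take first $c'=\del^-$, which is isotopic to $a_1$
in $\Si$. Pushing $D^+$ around $F$ permutes the pairs of pants with cuffs $\del^+$
and $\del^-$, and it induces all the inner automorphisms of $\pi_1(F,x)$. Therefore
$\Pi$ contains the whole conjugacy class of $\del^-$. This means that $\Pi$ is the
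full preimage of a subgroup $\Pi'\subset\pi_1(\Si',x)$.

Let $\Lambda\subset\pi_1(\Si',x)$ be the set of classes $\ell_P^{\pm1}$ with
$c'\in\cA'$. Every curve of $\cA'$ occurs, because it can be joined to $\del^+$ by
an arc. We check that $\Lambda$ is invariant under conjugation. Given a loop $m$ in
$\Si'$ based at $x$ and missing the ramification points, push $D_1$ around the
projection of $m$. We use an isotopy of $S$ which is constant near
$p_3,\ldots,p_{2n}$ and ends with a map equal to the identity on $D_1$. This isotopy
lifts to $\Si'$, where it drags $x$ around $m$. The final map of the lifted isotopy
fixes $D^+$ and $D^-$ and covers a diffeomorphism of $S$. Hence it preserves
$\Si_1$ and $\cA'$, and therefore $\Lambda$. On the other hand, it acts on
$\pi_1(\Si',x)$ as conjugation by $m^{\pm1}$.

It follows that $\Phi_*(\Lambda)$ is invariant under conjugation too. Both $\Lambda$
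and $\Phi_*(\Lambda)$ lie in $\Pi'$ by~\eqref{e:lP}, so Lemma~\ref{l:pi1} gives
$\Pi'=\pi_1(\Si',x)$. The claim is proved.

Now let $c\subset\Si_1$ be a curve meeting $a_2$ once. The subarc of $a_2$ from
$\del^+$ to $c$ determines a pair of pants with cuffs $\del^+$, $c$ and $c''$, where
$c''$ is disjoint from $a_2$. By the claim $t_ct_{c''}^{-1}\in\cE$, so
$t_c(a_2)\in\cV$. Therefore $c=t_{a_2}t_c(a_2)\in\cV$.

Next let $y$ be a nonseparating curve disjoint from $a_1\cup a_2$. Take a curve
dual to $y$ and disjoint from $a_1\cup a_2$, and form its band sum with a parallel
copy of $a_1$. This gives a curve $c\subset\Si_1$ meeting each of $a_2$ and $y$
once. By the previous paragraph both $c$ and $t_y(c)$ belong to $\cV$, and so
$y=t_ct_y(c)\in\cV$.

If we choose the Humphries curves with $e_1=a_1$ and $e_2=a_2$, we have shown that
all of them lie in $\cV$. The statement now follows from~\eqref{e:VE}.
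\end{proof}

Fix, once and for all, the class $\Phi_0$ coming from some fibered knot of genus
$g$. Proposition~\ref{p:two} and Lemma~\ref{l:moves} give
\[
X(1,\Phi,\psi)\cong X(1,\Phi,\Phi_0)\cong X(1,\Phi_0,\Phi)\cong X(1,\Phi_0,1),
\]
which proves Part~(1) of Theorem~\ref{t:main}.

For Part~(2) we must add a third copy of $W$. Classes $\ga+k\de$ with $k\neq0$ are
not covered by Lemma~\ref{l:pants}(1), so we have to keep track of the coordinate
$k$. We will use one particular pair of pants $P_0$. Its cuffs are $a_1$, a curve
$a'\in\cA'$ covering an arc from $p_3$ to $p_4$ which runs once along a
nonseparating loop of $S^\circ$, and a third curve $a''$. The classes of $a_1$ and
$a'$ are independent modulo $2$, so all three cuffs are nonseparating.

\begin{lemma}\label{l:kappa}
Let $(\psi_1,\psi_2)$ be a knot pair. There are an integer $d\geq0$ and a function
$\ka$ from oriented, nonseparating curves to $\Z/d\Z$ such that the class
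$\ga+k\de$ on $T_c$ vanishes in $U(\psi_1,\psi_2)$ if and only if
$k\equiv\ka(c)\bmod d$. Moreover:
\begin{enumerate}
\item[(1)] $\ka(-c)=-\ka(c)$, and $\ka=0$ on $\psi_1(\cA)\cup\psi_2(\cA)$;
\item[(2)] $\ka(t_b(c))=\ka(c)+f_b(c)\,\ka(b)$;
\item[(3)] if $c_0,c_1,c_2$ are nonseparating and are the oriented boundary of a
pair of pants, then $\ka(c_0)+\ka(c_1)+\ka(c_2)=-1$;
\item[(4)] if $d$ is even, there is a quadratic form $q$ with
$q(c)\equiv\ka(c)+1\bmod 2$ for every nonseparating curve $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\psi_1=1$, and we put $\Ext=\Ext(U(\psi_1,\psi_2))$. By
Proposition~\ref{p:two}, the subgroup $\{f:(1,f)\in\Ext\}$ of $H^1(\Si;\Z)$ is
invariant under $\Mod(\Si)$. This group is transitive on primitive vectors, so the
subgroup equals $dH^1(\Si;\Z)$ for some $d\geq0$.

Fix a nonseparating curve $c$ and consider the set of $k$ for which $\ga+k\de$
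vanishes. It is nonempty by Proposition~\ref{p:two}. It is invariant under adding
$\pm d$, since $f(c)=1$ for some $f$. If it contains $k$ and $k'$, then
$(1,(k-k')f_c)\in\Ext$ by~\eqref{e:twist}, and so $d$ divides $k-k'$. The set is
therefore a coset of $d\Z$, which we call $\ka(c)$. Part (1) is clear, and
\begin{equation}\label{e:equiv}
\ka(\psi(c))=\ka(c)+f(c)\qquad\text{for every}\ (\psi,f)\in\Ext.
\end{equation}
Applying~\eqref{e:equiv} to $(t_b,kf_b)$ with $k\equiv\ka(b)$ gives (2).

For $P_0$ we have $\ka(a_1)=\ka(a')=0$, while $\ka(a'')=-1$ by
Lemmas~\ref{l:pants}(2) and~\ref{l:W}. Any pair of pants with nonseparating cuffs
has connected complement, so it is of the form $\psi(P_0)$. By
Proposition~\ref{p:two} some $(\psi,f)$ lies in $\Ext$. Since $f$ vanishes on the
sum of the cuffs, (3) follows from~\eqref{e:equiv}.

Finally let $d$ be even, and define $q$ by $q(e_i)\equiv\ka(e_i)+1$ on the basis
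$e_1,\ldots,e_{2h}$. By (3) the same congruence holds for $e_0$. Every quadratic
form satisfies $q(t_b(c))=q(c)+(b\cdot c)(q(b)+1)$. Comparing with (2), we see that
the set of curves for which the congruence holds is invariant under the Humphries
twists and their inverses. So it contains every nonseparating curve.
\end{proof}

Call a nonseparating curve $c$ \emph{admissible} if $\ka(c)=0$, and let $\Gamma$ be
the group generated by the twists along admissible curves. By
Lemma~\ref{l:kappa}(2), this group preserves $\ka$.

\begin{lemma}\label{l:euclid}
The following hold:
\begin{enumerate}
\item[(1)] every one-holed torus in $\Si$ contains an admissible curve;
\item[(2)] let $k\in\Z/d\Z$, and let $c$ and $c'$ be nonseparating curves which are
either equal, or disjoint with nonseparating union; then there is an oriented curve
$b$ with $\ka(b)=k$ which meets each of them once;
\item[(3)] $\Gamma$ acts transitively on unoriented admissible curves.
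\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take two curves meeting once in the torus. By Lemma~\ref{l:kappa}(2), twisting
one along the other changes the pair of values of $\ka$ by an elementary operation.
Lift the two values to $\Z$ and run the Euclidean algorithm.

(2) Start with any oriented curve $b$ meeting each of $c$ and $c'$ once. The
complement of $c\cup b\cup c'$ is connected and has genus at least $h-2\geq1$, so it
contains an admissible curve $v$. Join $v$ to either side of $b$ by an arc in this
complement. The third cuff of the resulting pair of pants still meets $c$ and $c'$
once. By Lemma~\ref{l:kappa}(3), when it is oriented parallel to $b$ its value is
$\ka(b)+1$ or $\ka(b)-1$, according to the side chosen. Repeating this step we
reach $k$.

(3) Suppose first that the admissible curves $c$ and $c'$ lie in disjoint one-holed
tori. By (2) there is an admissible $b$ meeting each of them once, and
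$t_bt_{c'}t_ct_b(c)=c'$. In view of (1), it is now enough to show that any two
one-holed tori are joined by a sequence in which consecutive members are disjoint.
We use a trick of Putman~\cite{Pu08}. Let $\Theta$ be a neighborhood of
$e_1\cup e_2$. All the Humphries twists except $t_{e_3}$ preserve $\Theta$. The tori
$\Theta$ and $t_{e_3}^{\pm1}(\Theta)$ lie in a neighborhood of
$e_1\cup e_2\cup e_3$, whose complement contains a one-holed torus. By induction on
the length of a word in the Humphries twists, $\Theta$ is joined to each of its
images, that is, to every one-holed torus.
\end{proof}

We say that $\psi\in\Mod(\Si)$ is \emph{compatible} with a quadratic form $q$ if
$q=1$ on $\psi(\cA)$. A tuple is \emph{even} if all its entries are compatible with
one and the same form. By~\eqref{e:span}, a knot pair is compatible with at most one
form.

\begin{prop}\label{p:three}
Let $(\psi_1,\psi_2)$ be a knot pair, $\psi_3\in\Mod(\Si)$ and
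$U=U(\psi_1,\psi_2,\psi_3)$.
\begin{enumerate}
\item[(1)] If $\psi_1$, $\psi_2$, $\psi_3$ are compatible with $q$, then
$\cE(U)\supset\Mod[q]$.
\item[(2)] If $(\psi_1,\psi_2,\psi_3)$ is not even, then $\cE(U)=\Mod(\Si)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $d$, $\ka$ and $\Gamma$ be those of the knot pair. By Lemma~\ref{l:pants}(1),
the set $\cV(U)$ contains $\psi_3(\cA)$ and all the admissible curves. In particular
$\Gamma\subset\cE(U)$. The set $\psi_3(\cA)$ contains all the nonseparating curves of
a one-holed torus, so by Lemma~\ref{l:euclid}(1) it contains an admissible curve
$v$.

We first show that every curve $c$ with $\ka(c)=-2$ lies in $\cV(U)$. There is a
one-holed torus disjoint from $c$, and it contains an admissible curve. After
applying an element of $\Gamma$ we may assume that this curve is $v$, by
Lemma~\ref{l:euclid}(3). Choose a pair of pants having $c$ as an oriented boundary
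curve and $v$ as a second cuff. The third cuff $c_1$ is nonseparating, and
$\ka(c_1)=1$ by Lemma~\ref{l:kappa}(3). Thus $\ga+\de$ on $T_{c_1}$ vanishes in
$U(\psi_1,\psi_2)$, while $\ga+\de$ on $T_v$ vanishes in $U(\psi_3)$ by
Lemma~\ref{l:W}. Lemma~\ref{l:pants}(2) gives $c\in\cV(U)$.

Now let $x$ be a nonseparating curve with $\ka(x)\in2(\Z/d\Z)$. By
Lemma~\ref{l:euclid}(2) there is a curve $b$ meeting $x$ once with $\ka(b)=-2$. We
have just seen that $t_b\in\cE(U)$. Each twist along $b$ changes the coordinate
$\ka(x)$ by $\pm2$, so some $t_b^i(x)$ is admissible. Hence $x\in\cV(U)$.

If $d$ is odd, this applies to every nonseparating curve. Then $\cE(U)=\Mod(\Si)$
and both statements hold. If $d$ is even, the form $q$ of Lemma~\ref{l:kappa}(4) is
the unique form compatible with $\psi_1$ and $\psi_2$. We have shown that $\cV(U)$
contains all nonseparating curves with $q=1$, so (1) follows from
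Lemma~\ref{l:spin}. If $\psi_3$ is not compatible with $q$, then $\cV(U)$ also
contains a nonseparating curve with $q=0$. By Lemma~\ref{l:spin} and~\eqref{e:VE}
it contains all of them, and this proves (2).
\end{proof}

The last ingredient is the following:

\begin{lemma}\label{l:Q}
Let $\cQ$ be the set of quadratic forms equal to $1$ on $\cA$. If $\cQ$ is nonempty,
then $n$ is even and $\cZ$ acts transitively on $\cQ$.
\end{lemma}

\begin{proof}
The $n$ disjoint curves $a_1,a_3,\ldots,a_{2n-1}$ have zero sum modulo $2$.
Evaluating $q\in\cQ$ on this sum shows that $n$ is even.

The span of $\cA$ modulo $2$ contains the homology of $\pi^{-1}(D)$ and the classes
$b^L+b^R$ for $b\in H_1(S^\circ;\Z/2)$. The difference of two quadratic forms is
linear, so an element of $\cQ$ is determined by its values on the classes $b^R$.
Push $D_1$ along a loop $\ell\subset S^\circ$, joined to $D_1$ by a path in $D$.
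This lifts to an element $\zeta\in\cZ$, under which exactly one of $\del^+$ and
$\del^-$ travels through $S^R$. Therefore $\zeta(b^R)=b^R+(\ell\cdot b)\,a_1$ modulo
$2$, and
\[
q(\zeta(b^R))=q(b^R)+\ell\cdot b .
\]
As $\ell$ varies, $b\mapsto\ell\cdot b$ runs through all linear functions.
\end{proof}

We can now prove Theorem~\ref{t:main}(2). In fact we consider any manifold
$X=X(1,\Phi,\psi_3,\psi_4)$, with $\psi_3$ and $\psi_4$ arbitrary. A spin structure
on $X$ induces a quadratic form on a regular fiber, and this form equals $1$ on each
curve bounding a disk of self-intersection $-1$ relative to the fiber~\cite{St01}.
By Lemma~\ref{l:W}, if $X$ is spin then $(1,\Phi,\psi_3,\psi_4)$ is even.

Suppose first that the quadruple is not even, so that $X$ is not spin. Since
$(1,\Phi)$ is compatible with at most one form, after possibly exchanging $\psi_3$
and $\psi_4$ we may assume that $(1,\Phi,\psi_3)$ is not even. Fix
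$\omega\in\Mod(\Si)$ taking $a_1$ to the cuff $a''$ of $P_0$. Every $q\in\cQ$ has
$q(a'')=q(a_1)+q(a')=0$, so the pair $(1,\omega)$ is not even. We apply
Proposition~\ref{p:three}(2) and Lemma~\ref{l:moves} three times, to the triples
$(1,\Phi,\psi_3)$, $(1,\Phi,\omega)$ and $(1,\Phi_0,\omega)$ respectively. This
gives
\[
X\cong X(1,\Phi,\psi_3,\omega)\cong X(1,\Phi,\Phi_0,\omega)\cong
X(1,1,\Phi_0,\omega),
\]
and the last manifold depends only on $n$ and $g$.

Suppose now that the four entries are compatible with a form $q$. Then $q\in\cQ$ and
$n$ is even, so $E(n)$ is spin, and so is every $E(n)_K$. The manifold
\[
X_0=X(1,\Phi_0,1,\Phi_0)
\]
is the union of two copies of the spin manifold $U(1,\Phi_0)$. They are glued by a
reflection of the factor $S^1$, which preserves the spin structure on the boundary.
Hence $X_0$ is spin, and $(1,\Phi_0)$ is compatible with some $q_0\in\cQ$. By
Lemma~\ref{l:Q} there is $\zeta\in\cZ$ with $q\circ\zeta=q_0$, and then the knot
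pair $(\zeta,\zeta\Phi_0)$ is compatible with $q$.

If $\psi$ and $\psi'$ are both compatible with $q$, then $q\circ\psi$ and
$q\circ\psi'$ lie in $\cQ$, so $\psi'\in\Mod[q]\cdot\psi\cdot\cZ$ by
Lemma~\ref{l:Q}. Proposition~\ref{p:three}(1) and Lemma~\ref{l:moves} therefore
allow the following move. In a quadruple compatible with $q$, an entry can be
replaced by any other class compatible with $q$, provided that two of the remaining
entries form a knot pair. Using this move four times we obtain
\[
X\cong X(1,\Phi,\zeta,\zeta\Phi_0)\cong X(\zeta,\zeta\Phi_0,\zeta,\zeta\Phi_0)
\cong X_0 .
\]
In particular $X$ is spin. Thus the spin manifolds of our family are all
diffeomorphic to $X_0$, and the others are all diffeomorphic to
$X(1,1,\Phi_0,\omega)$. Being spin is invariant under homeomorphisms, so the last
sentence of the theorem follows as well, and Theorem~\ref{t:main} is proved.

The same discussion justifies Remark~\ref{r:spin}. An even quadruple exists only
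when $n$ is even. In that case $X_0$ is a spin fiber sum, whereas
$X(1,\Phi_1,\omega,\omega\Phi_2)$ is never spin.

\end{document}
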